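\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\TT}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Li}{Li}\DeclareMathOperator{\Frob}{Frob}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Siegel cusp forms and a single discriminant]{Almost any one fundamental discriminant determines a Siegel cusp form of degree 2, up to lifts}
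\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Siegel cusp form of degree $2$ and level one outside the Maass space has a non-zero Fourier coefficient of discriminant $D$ for $100\%$ of the negative fundamental discriminants $D$. More precisely, for almost all $D$, the coefficients of the single discriminant $D$ determine every cusp form of a given weight modulo the Maass space. It follows that, over almost every imaginary quadratic field, the spinor $L$-function of a non-lift has many class group twists with non-zero central value. The key step is a non-vanishing theorem for half-integral weight forms of slowly growing level, proved by reduction modulo $2$.
\end{abstract}

\maketitle

\section{Introduction}

Put $\Gamma=\Sp_4(\Z)$ and write $S_k(\Gamma)$ for the Siegel cusp forms of degree $2$ and weight $k$. The Fourier coefficients $a(F,T)$ of $F\in S_k(\Gamma)$ are attached to the proper equivalence classes of positive definite integral forms $T=[a,b,c]=ax^2+bxy+cy^2$. For each fundamental discriminant $D<0$ they therefore define a function $a(F,\cdot)$ on the class group $\Cl_D$ of $\Q(\sqrt D)$. This function is constant if $F$ lies in the Maass space $\mathcal M_k$, the span of the Saito--Kurokawa lifts. (For odd $k$ we have $\mathcal M_k=0$.)

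Sharpening a result of Zagier \cite{Za} on primitive coefficients, Saha \cite{Sa} proved that if $F\ne0$, then $a(F,\cdot)$ is non-zero on $\Cl_D$ for infinitely many $D$. The number of such $D$ with $|D|\le X$ was shown to be $\gg X^{5/8-\epsilon}$ by Saha--Schmidt \cite{SS} and $\gg X^{1-\epsilon}$ by J\"a\"asaari--Lester--Saha \cite{JLS}. See B\"ocherer--Das \cite{BD} and Das--Sarkar \cite{DS} for higher degree. These bounds leave open the possibility that all the coefficients of discriminant $D$ vanish for almost all $D$. We prove that the opposite holds outside the Maass space.

\begin{theorem}\label{main}
Let $k$ and $R$ be positive integers. The following holds for all negative fundamental discriminants $D$ outside a set of natural density zero. If $F\in S_k(\Gamma)$ satisfies $a(F,cx^R)=a(F,c)$ for all $c,x\in\Cl_D$, then $F\in\mathcal M_k$.
\end{theorem}

Take $R=1$. Then a form $F\notin\mathcal M_k$ has a non-zero coefficient of discriminant $D$ for almost all $D$. Moreover the exceptional set does not depend on $F$, so two forms whose coefficients agree at one typical discriminant differ by an element of $\mathcal M_k$.

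One motivation in \cite{Sa} was to obtain a $\GSp(4)$ analogue of the non-vanishing theorems for twists of $\GL(2)$ $L$-functions. The conjectures needed there have since been proved by Furusawa and Morimoto \cite{FM}. For an eigenform $F$ let $\pi_F$ be its automorphic representation. For a character $\Lambda$ of $\Cl_D$ let $\theta(\Lambda)$ be its automorphic induction to $\GL(2)$.

\begin{theorem}\label{Lvalues}
Let $F\in S_k(\Gamma)$ be a Hecke eigenform that is not a Saito--Kurokawa lift, and let $H\ge1$. For all negative fundamental discriminants $D$ outside a set of natural density zero, at least $H$ characters $\Lambda$ of $\Cl_D$ satisfy $L(\frac12,\pi_F\times\theta(\Lambda))\ne0$.
\end{theorem}

\begin{remark}
We prove nothing about non-vanishing inside $\mathcal M_k$. For a lift, non-vanishing at almost all $D$ amounts to the even case of Goldfeld's conjecture for an elliptic eigenform of level one. That case was recently settled for elliptic curves \cite{Sm,OA,BT}. Theorem \ref{Lvalues} is a density one statement of the same kind for $L$-functions of degree $8$, and its proof does not use those works.
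\end{remark}

As in \cite{Sa}, we pass from $F$ to its Fourier--Jacobi coefficients and from these to forms of weight $k-\frac12$. We then study the latter $2$-adically. Fix an isomorphism $\C\cong\overline\Q_2$ and let $v$ be the valuation with $v(2)=1$. An elliptic newform $\sigma$ now has a semisimple Galois representation $\bar\rho_\sigma$ over $\overline\F_2$. We call $\sigma$ \emph{large} if the image of $\bar\rho_\sigma$ is conjugate to $\SL_2(\F_\sigma)$ for a finite field $\F_\sigma$ with at least $8$ elements. We call $f=\sum a(f,n)e(n\tau)\in S_{k-1/2}(N,\chi)$ \emph{regular} if
\begin{itemize}
\item the order of $\chi$ is a power of $2$,
\item $a(f,n)=0$ whenever $(n,N)>1$, and
\item $f$ is a sum of eigenforms of the $T(p^2)$, $p\nmid N$, whose Shimura lifts are large.
\end{itemize}
A \emph{square class} at a finite set of primes $S$ is an element of $\prod_{p\in S}\Z_p^\times/\Z_p^{\times2}$.

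\begin{theorem}\label{half}
Fix positive integers $k\ge3$, $w$, $A$, $C$, a totally ramified finite extension $E/\Q_2$, a finite set of primes $S_0\ni2$ and a square class $\xi_0$ at $S_0$. Let $X\to\infty$ and put $Y=\log\log X$. For $1\le\alpha\le A$ let $(g^\alpha_{il})_{i,l}$ be a $w\times w$ matrix of regular forms, which may depend on $X$. Assume the following.
\begin{enumerate}
\item The forms in any one row share a character and a level $N\le(\log Y)^C$ composed of primes in $S_0$. Their coefficients and character values lie in $E$, and they are supported on integers that lie in $\xi_0$ at the primes dividing $N$.
\item Each Shimura lift $\sigma$ that occurs has $|\F_\sigma|\ge Y^{10}$. If $\sigma$, $\sigma'$ occur in two different rows among the $Aw$ rows, then $\ker\bar\rho_\sigma\ne\ker\bar\rho_{\sigma'}$.
\item For each $\alpha$ there are $n_1,\dots,n_w$ with $v\big(\det(a(g^\alpha_{il},n_i))_{i,l}\big)\le(\log Y)^C$.
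\end{enumerate}
Then, apart from a proportion at most $(1-2^{-w})^A+o(1)$, every squarefree $n\le X$ in $\xi_0$ satisfies $v\big(\det(a(g^\alpha_{il},n))_{i,l}\big)\le Y^{1/4}$ for some $\alpha$.
\end{theorem}

For $w=A=1$ this says that at least half of the coefficients in question are non-zero. The purpose of the growing level is that a typical $n\le X$, which has about $Y$ prime factors, then has no large prime factor at which a Hecke eigenvalue vanishes modulo $2$. To deduce Theorem \ref{main} we show that the Fourier--Jacobi coefficients of a form $F\notin\mathcal M_k$ contain large newforms, and that the other newforms contribute a $2$-adically negligible amount at a typical $D$.

\begin{remark}
Several ideas below have earlier sources. Ono and Skinner \cite{OS} applied Chebotarev's theorem to half-integral weight forms by way of the congruence $\theta\equiv1\pmod 2$. Bella\"iche \cite{Be} related the distribution of coefficients to the image of Galois over a Hecke algebra. Our way of forcing a large image adapts the good dihedral primes of Khare--Wintenberger \cite{KW}. The spinor Euler factor enters the theory of Fourier--Jacobi coefficients in \cite{KS,Gr}. The induction in Lemma \ref{val} is of a type that goes back to Zhao \cite{Zh}, see also \cite{KN}, and the duality argument in Proposition \ref{selmer} is Kolyvagin's.
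\end{remark}

\section{Siegel cusp forms of degree 2}

Here we deduce Theorems \ref{main} and \ref{Lvalues} from Theorem \ref{half}. We may suppose that $S_k(\Gamma)\neq\mathcal M_k$.

\subsection{Notations}\label{jac}

We write $C(D,r)$, with $D=r^2-4mn$, for the coefficients of a Jacobi cusp form of weight $k$ and index $m$. They depend on $r$ only modulo $2m$. The Fourier--Jacobi coefficient $\phi_m(F)$ has $C(D,r)=a(F,[m,r,n])$. We recall some facts from \cite{EZ,SZ}.

For a prime $p$, the index-raising operators $U^J_p$ and $V^J_p$ produce forms with coefficients
\begin{equation}\label{UV}
C(D/p^2,r/p)\qquad\text{and}\qquad C(D,r)+p^{k-1}C(D/p^2,r/p),
\end{equation}
where the very last term is present only if $p$ divides $[m,r,n]$ (here $m$ is the new index). The cusp forms of index $m$ have a basis consisting of the forms $\phi_\sigma|U^J_lV^J_d$. Here $\sigma$ runs over the newforms of weight $2k-2$, level $m/l^2d$, trivial character and root number $-1$. The Jacobi newform $\phi_\sigma$ has real coefficients $C_\sigma(D,r)$ and the same Hecke eigenvalues $\lambda_\sigma(p)$ as $\sigma$. Changing the sign of $r$ at one prime dividing the level multiplies all the $C_\sigma(D,r)$ by one and the same sign. By Gross--Kohnen--Zagier \cite[II.4, Cor.~1]{GKZ}, there is $c_\sigma\ne0$ such that
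\begin{equation}\label{gkz}
C_\sigma(D,r)^2=c_\sigma|D|^{k-3/2}L(\sigma\otimes\chi_D,k-1)
\end{equation}
for fundamental $D\equiv r^2$ prime to the level.

Let $h_\mu=\sum_DC(D,\mu)e(|D|\tau/4m)$ be the theta components of a form $\phi$ of index $m$. They transform by the Weil representation. If $\Phi$ is a function on $\Z/2m\Z$ with $\Phi(u\mu)=\chi(u)\Phi(\mu)$ for all units $u$, then $\sum_\mu\Phi(\mu)h_\mu(4m\tau)$ lies in $S_{k-1/2}(16m^2,\chi\chi_{-4}^k)$. For $p\nmid2m$ this construction carries the Hecke operator at $p$ to $\bar\chi(p)T(p^2)$.

Fix $\kappa\in\{1,4,8\}$ and an odd $n_0$ such that $-\kappa n$ is a fundamental discriminant for all squarefree $n\equiv n_0\pmod8$. It suffices to treat the discriminants of this shape. For odd $m$, and a character $\chi$ of $2$-power order modulo the radical of $m$, put
$$h_\chi(\phi)=\sum_{n\equiv n_0\ (8)}\ \sum_{r\bmod 2m}\chi(r)C(-\kappa n,r)\,e(n\tau).$$
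This form has level $2^{10}m^2$ and a character of $2$-power order. It is supported on those $n\equiv n_0\pmod 8$ for which $-\kappa n$ is the square of a unit modulo $m$. Its $\sigma$-part has Shimura lift $\sigma\otimes\chi$, with the same residual representation as $\sigma$. By \eqref{UV}, the $n$-th coefficient of the $\sigma$-part is, for such $n$,
\begin{equation}\label{part}
\gamma\,\chi(r)C_\sigma(-\kappa n,r),\qquad r^2\equiv-\kappa n\pmod{4m},
\end{equation}
where $\gamma$ does not depend on $n$ or $r$. If $\phi=\phi_\sigma|V^J_d$, we can choose the parities of the components of $\chi$ so that $\gamma\ne0$. Then $h_\chi(\phi)\ne0$ by \eqref{gkz}, since by \cite{FH} some twist with the prescribed local behaviour at $2m$ has non-zero central value.

\subsection{A large newform in the Fourier--Jacobi expansion}

Let $\ell\equiv1\pmod8$ and $q\ge5$ be primes with $(\frac q\ell)=1$, and let $u$ be a non-residue modulo $\ell$. Put $S_\ell=[\ell^3,0,u]$ and $S_q=[0,q,1]$. For $t\in\Q$ write $T^t(x,y)=T(x+ty,y)$, and set
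$$\delta(F,T)=a(F,T)-a(F,T^{1/\ell})-a(F,T^{1/q})+a(F,T^{1/\ell+1/q}).$$

\begin{lemma}\label{delta}
If $F\notin\mathcal M_k$, then $\delta(F,T)\ne0$ for some primitive $T$ with $T\equiv S_p\pmod{p^4}$ for $p=\ell,q$.
\end{lemma}

\begin{proof}
Let $p\in\{\ell,q\}$ and let $\pi_p$ be the local component of an eigenform that is not a lift, with spherical vector $y_p$. By Weissauer \cite{We}, $\pi_p$ is a tempered unramified principal series. The forms $S_p$ and $S_p^{1/p}$ are the restrictions of the maximal form $[\ell,0,u]$, respectively $[0,1,1]$, to two different sublattices of index $p$. Both restrictions are primitive, so a unit $\varepsilon$ of the associated quadratic algebra carries one sublattice to the other. Choose a character $\Lambda$ of this algebra, trivial on $\Q_p^\times$ and of conductor exponent one, with $\Lambda(\varepsilon)\ne1$.

The representation $\pi_p$ has a $\Lambda$-Bessel model, and by a theorem of Sugano its spherical vector is non-zero at $\diag(p^2,p,1,p)$; see \cite[Prop.~2.1]{CMS}. So the spherical Bessel function takes different values at the two sublattices. In other words, let $g_p$ be the image of $\mat1{1/p}01$ in the Siegel Levi subgroup. Then a functional transforming under the Siegel unipotent radical by the character attached to $S_p$ is non-zero on $y_p-g_py_p$. Hence the projection of $y_p-g_py_p$ to this character, over any compact open subgroup of the unipotent radical, is non-zero.

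Decompose $F$ into joint eigenvectors of the spherical Hecke algebras of $\Sp_4(\Q_\ell)$ and $\Sp_4(\Q_q)$. The summands generate pairwise inequivalent irreducible representations of the product of these groups. One of them is the representation generated by a vector $y_\ell\otimes y_q$ as above. Consequently
$$G=\sum_{T\equiv S_\ell\,(\ell^4),\ T\equiv S_q\,(q^4)}\delta(F,T)e(\tr TZ)$$
is a non-zero Siegel cusp form whose level is a power of $\ell q$.

We finish with Zagier's argument. Take a non-zero Fourier--Jacobi coefficient of $G$, of index $m$ say. Its first non-zero Taylor coefficient in the elliptic variable is an elliptic cusp form whose level is a power of $\ell q$. By Atkin--Lehner theory this form has a non-zero $n$-th coefficient with $n$ prime to every $p\mid m$ other than $\ell,q$. This yields a form $T=[m,r,n]$ as required.
\end{proof}

\begin{proposition}\label{large}
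There is a finite set of primes $\mathcal P$, of cardinality bounded in terms of $k,\ell,q$ and with elements as large as we please, that has the following property. For all $F\notin\mathcal M_k$ and $j\ge3$ there are $p_0\in\mathcal P$ and a large newform $\sigma$, of level divisible by $\ell^3q^j$, such that $\phi_{p_0\ell^3q^j}(F)$ has non-zero $\sigma$-part.
\end{proposition}

\begin{proof}
Since $S_k(\Gamma)$ is finite-dimensional, finitely many forms $T$ suffice in Lemma \ref{delta}. For each of their discriminants $\Delta$ and each primitive class of discriminant $\Delta$, put into $\mathcal P$ one large prime represented by that class.

\emph{Choice of the index.} Let $\delta(F,T)\ne0$, with $T$ of discriminant $\Delta$. Then $\Delta\in\ell^3u\Z_\ell^{\times2}$ and $\Delta\in q^2\Z_q^{\times2}$. So there is a primitive form $[\ell^3q^j,b,c]$ of discriminant $\Delta$: take $\ell^2\mid b$, and $b$ close to $\sqrt\Delta+q^{j-1}$ in $\Z_q$. By composition, $T(\mathbf e)=m:=p_0\ell^3q^j$ for some $p_0\in\mathcal P$ and some primitive vector $\mathbf e=(x,y)$. The congruences on $T$ force $\ell^2q\mid y$ and $m/\ell^3\equiv x^2\pmod\ell$. Thus $(\frac{p_0}\ell)=1$.

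For $t\in\{0,\frac1\ell,\frac1q,\frac1\ell+\frac1q\}$, the form $T^t$ is the restriction of $T$ to $L_t=\Z(1,0)+\Z(t,1)$, and $\mathbf e\in L_t$. The vector $\mathbf e$ is primitive in $L_t$. Indeed, if $\mathbf e/p\in L_t$, then $p\in\{\ell,q\}$ and $p\nmid y/p$, so $p\nmid T(\mathbf e/p)$, contrary to $p^3\mid m$. Therefore $T^t$ is equivalent to a form $[m,r_t,n_t]$, and $(n_t,\ell q)=1$ by primitivity. The lattices $L_t$ and $L_{t+1/p}$ both have index $p$ in $L_t+\Z\mathbf e/p$, whence $r_{t+1/p}\equiv r_t\pmod{2m/p}$.

By \eqref{UV}, the functional $\sum_t\pm C(\Delta,r_t)$ vanishes on the images of $U_p^J$ and $V_p^J$ for $p=\ell,q$. It does not vanish on $\phi_m(F)$. So it is non-zero on the $\sigma$-part $\phi$ of $\phi_m(F)$, for some $\sigma$ of level divisible by $\ell^3q^j$. It remains to show that $\sigma$ is large.

\emph{The local type at $\ell$.} Let $h_\mu$ be the theta components of $\phi$. For some $r\equiv0\pmod{\ell^2}$ and $\nu\not\equiv0\pmod\ell$, the form $\sum_{s\bmod\ell}e(\nu s/\ell)h_{r+2sm/\ell}$ has a non-zero coefficient at the exponent $x_0=|\Delta|/4m\in\Z_\ell^\times$. So for some character $\psi$ modulo $2m$ the same is true of
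$$\sum_{a}\psi(a)H_a,\qquad H_a=\sum_{s\bmod\ell}e(\nu s/\ell)h_{a(r+2sm/\ell)}.$$
Let $g$ be the part of this sum with exponents in $x_0\Z_\ell^{\times2}$. Then $g(4m\tau)$ is a non-zero form with nebentypus, on which $T(p^2)$ acts by $\psi(p)\lambda_\sigma(p)$.

Let $\Gamma'$ be the group of $\mat abcd\in\SL_2(\Z[1/\ell])$ that are congruent to $1$ modulo $4m/\ell^3$ and have $a,d\in1+\ell\Z_\ell$, $b\in\ell^{-1}\Z_\ell$, $c\in\ell^2\Z_\ell$. Its closure in $\SL_2(\Q_\ell)$ is a pro-$\ell$ Iwahori subgroup. The function of $\mu$ defining $H_a$ is supported on multiples of $\ell^2$, and its Fourier transform is supported on one unit class $\nu'$ modulo $\ell$. By the formulas for the Weil representation, the weight $k$ form $H_a(\tau)\theta(\ell^2\tau)$ therefore transforms under $\Gamma'\cap\SL_2(\Z)$ by $e(\pm c\nu'^2/4m)$; here $\theta=\sum_{n\in\Z}e(n^2\tau)$.

Separating the exponents modulo $\ell$, we see that $g(\tau)\theta(\ell^2\tau)$ is a sum of forms that transform under $\Gamma'$ by characters $\psi_\ell(xb+yc)$. Here $\psi_\ell$ is the standard character of $\Q_\ell$, $x\in\Z_\ell^\times$ and $xy\in\ell^{-3}u\Z_\ell^{\times2}$. Up to twist, such a character is a ramified simple stratum for the field $K_\ell=\Q_\ell(\sqrt{xy})=\Q_\ell(\sqrt{\ell u})$. An irreducible representation of $\GL_2(\Q_\ell)$ containing it has parameter $\mathrm{Ind}_{K_\ell}^{\Q_\ell}\omega$, where $\omega$ differs from its conjugate on wild inertia \cite[\S\S19, 34]{BH}.

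Scale $g$ to be integral and non-zero modulo the maximal ideal. Since $\theta\equiv1\pmod2$, the reduction of $g(4m\tau)$ is that of a weight $k$ form, all of whose newform constituents have such a parameter at $\ell$. By the congruence \eqref{square} below, $\bar\rho_\sigma$ agrees with the residual representation of one of these newforms, up to a twist and an automorphism of $\overline\F_2$. So $\bar\rho_\sigma$ is irreducible at $\ell$. Its local image is dihedral of order divisible by $\ell$, with quadratic field $K_\ell$.

By Dickson's classification, the global image is dihedral or equal to some $\SL_2(\F)$. In the first case $K_\ell$ would be a completion of a quadratic field unramified outside $2p_0\ell q$. This is impossible, since $-1$, $2$, $p_0$, $q$ are squares in $\Q_\ell$. In the second case $|\F|\ge8$ because $\ell\ge17$.
\end{proof}

\subsection{Removing the oldforms}

Let $Q_F(t)=1-\lambda t+\mu t^2-\lambda q^{2k-3}t^3+q^{4k-6}t^4$ be the spinor Euler polynomial at $q$ of an eigenform $F$. Let $P(x)=\sum_{i=0}^bP_ix^i\in\Z[x]$ be a non-zero constant multiple of
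$$(1-x^R)\prod_FQ_F(q^{1-k}x),$$
where $F$ runs over an eigenbasis of $S_k(\Gamma)$. For $m=p_0\ell^3q^j$ with $j\ge b+3$, and any $F\in S_k(\Gamma)$, put
$$f_{m,\chi}(F)=\sum_iP_i\,h_\chi(\phi_{m/q^i}(F)).$$
If $T=[m,r,n]$ is primitive and $q\nmid r$, the classes of the forms $T\langle i\rangle=[m/q^i,r,q^in]$ are in geometric progression. Because of the factor $1-x^R$, we have for fundamental $D=-\kappa n$:
\begin{equation}\label{kill}
\text{if $a(F,\cdot)$ is invariant under $\Cl_D^R$, then }a(f_{m,\chi}(F),n)=0.
\end{equation}

\begin{lemma}\label{new}
Every $\sigma$ occurring in $f_{m,\chi}(F)$ has level divisible by $q^{j-b}$, and $\bar\rho_\sigma$ is ramified at $q$. For sufficiently large $j$, either $\bar\rho_\sigma$ is reducible or dihedral, or $\sigma$ is large and $\log|\F_\sigma|\gg_{q,b}q^{j/2}$.
\end{lemma}

\begin{proof}
Consider any index $m$ divisible by $q^4$. For $T=[m,r,n]$ with $q\nmid r$, put
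$$T_t=[m,\ qr+2tm/q,\ q^2n+tr+t^2m/q^2].$$
For a Jacobi form $\phi$ of index $m$ with coefficients $c(\cdot)$, put
$$\Pi\phi(T)=\sum_{t\bmod q}c(T_t)-q\,c(T_0)+(q-1)q^{k-1}c(T).$$
Only $T_0$ is divisible by $q$, so \eqref{UV} shows that $\Pi$ kills the images of $U^J_q$ and $V^J_q$. Also, $\Pi$ commutes with the Hecke operators at primes not dividing $2m$.

Now let $F$ be an eigenform and $\beta=q^{k-2}$. We abbreviate $a(F,T\langle i\rangle)$ to $x^i$. Andrianov's identity \cite{An} reads
$$\sum_{s\ge0}a(F,q^sT\langle i\rangle)t^s=Q_F(t)^{-1}(1-\beta xt)(1-\beta x^{-1}t)\,x^i.$$
Thus $a(F,q^sT\langle i\rangle)=A_sx^i$, where $A_1=\lambda-\beta(x+x^{-1})$ and $A_2=\lambda A_1-\mu+\beta^2$. Let $\Sigma$ be the sum of the coefficients of $F$ at the restrictions of $T\langle2\rangle$ to its $q+1$ sublattices of index $q$. The eigenvalue equation for $T(q)$, taken at $qT\langle2\rangle$, is $\lambda A_1x^2=A_2x^2+\beta\Sigma+q\beta^2x^2$. Hence $\Sigma=(\mu/\beta-(q+1)\beta)x^2$. The restrictions in question are the $T_t$ and $qT\langle3\rangle$, and $T_0=qT\langle1\rangle$. Therefore
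$$\Pi\phi_m(F)(T)=\Sigma-A_1x^3-qA_1x+(q-1)q\beta=q^kQ_F(q^{1-k}x).$$
This polynomial divides $P$. The assertion on levels follows for eigenforms, and hence for all $F$.

Suppose that $q^s$, with $s\ge3$, exactly divides the level of $\sigma$. The parameter of $\sigma$ at $q$ is a sum of two characters or is induced from a quadratic extension. In either case the conductor formula shows that the image of wild inertia has an element of order $q^i\ge q^{s/2-1}$. This order is preserved modulo $2$. If the element lies in $\SL_2(\F_{2^a})$, then $q^i\mid4^a-1$, so $a\gg_qq^i$. Dickson's classification completes the proof.
\end{proof}

\subsection{Some estimates on valuations}

In this subsection $F$ is a fixed form with coefficients in $\Z$, and $f=f_{m,\chi}(F)=\sum f_\sigma$. Implied constants may depend on $F$, $q$ and $R$. For a series $g$ we write $v(g)=\min_nv(a(g,n))$. Call an algebraic integer \emph{small} if its degree is $m^{O(1)}$ and its conjugates have absolute value at most $\exp(m^{O(1)})$. Taking norms, we see that a non-zero small number has valuation at most $m^{O(1)}$.

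There are $m^{O(1)}$ newforms of level dividing $m$, and they are distinguished by their eigenvalues at the primes $p\le m^{O(1)}$, $p\nmid2m$. So some operator $\mathcal T=\sum c_p\bar\chi(p)T(p^2)$, summed over these primes and with integers $|c_p|\le m^{O(1)}$, has distinct eigenvalues $t_\sigma$ on them. Put $\mathcal E_\sigma=\prod_{\sigma'\ne\sigma}(\mathcal T-t_{\sigma'})$. This operator does not decrease $v$, and $\mathcal E_\sigma f$ equals $f_\sigma$ times a non-zero small number. Its coefficients lie in the field generated by $t_\sigma$ and the values of $\chi$. By Hecke's bound for $F$, we conclude that
\begin{equation}\label{small}
v(f_\sigma)\ge-m^{O(1)},\qquad\text{and}\qquad a(\mathcal E_\sigma f,n)\text{ is small for }n\le m^{O(1)}.
\end{equation}
If $f_\sigma\ne0$, the least $n$ with $a(f_\sigma,n)\ne0$ is at most $m^{O(1)}$ by the valence formula, and it is squarefree by the Hecke relations.

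\begin{lemma}\label{val}
Suppose that $\bar\rho_\sigma$ is reducible or dihedral. If $n$ is squarefree and has at least $t$ prime factors in each reduced class modulo $8m$, then $v(a(f_\sigma,n))\ge t\,m^{-O(1)}-m^{O(1)}$.
\end{lemma}

\begin{proof}
We may assume that $a(f_\sigma,n)\ne0$. Let $n_1$ be the least index with $a(f_\sigma,n_1)\neq 0$. By \eqref{gkz}, \eqref{part} and \eqref{small}, it suffices to prove the stated bound for $v(\mathcal L(\chi_{-\kappa n})/\mathcal L(\chi_{-\kappa n_1}))$. Here, for a primitive quadratic character $\psi$ modulo $c$ and any constant $\Omega\ne0$,
$$\mathcal L(\psi)=\sum_{a\bmod c}\psi(a)[a/c],\qquad[x]=\Omega^{-1}\int_0^\infty\big(\sigma(x+iy)-\sigma(-x+iy)\big)y^{k-2}\,dy.$$

The number $[x]$ is the value at $(\tau-x)^{k-2}\{x,\infty\}$ of the modular symbol of $\sigma$ with a fixed sign. Up to a scalar, the values of that symbol on the Manin symbols are the unique solution of the Manin relations, the sign relation and $m^{O(1)}$ Hecke relations \cite{Me}. This linear system has $m^{O(1)}$ unknowns, and its coefficients are integers of the Hecke field with conjugates of size $m^{O(1)}$. By Cramer's rule we may choose $\Omega$ so that all these values are small integers of the Hecke field. Then $v([a/c])\ge-3k$ whenever $v(c)\le3$. Moreover $(\kappa n_1)^{k-2}\mathcal L(\chi_{-\kappa n_1})$ is small and non-zero, so its valuation is at most $m^{O(1)}$.

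The trace of $\bar\rho_\sigma$ vanishes at all primes in some reduced class modulo $8m$: the class of $1$ in the reducible case, and an inert class in the dihedral case. So $n$ has a set $\mathcal S$ of at least $t$ prime factors with $v(\lambda_\sigma(p))\ge\eta$, where $1/\eta\le m^{O(1)}$ is the degree of the Hecke field. For $\mathcal A\subset\mathcal S$ put $\chi_{\mathcal A}=\prod_{p\in\mathcal A}(\frac\cdot p)$. Write $\chi_{-\kappa n}=\psi\chi_{\mathcal S}$ and let $c_{\mathcal A}$ be the conductor of $\psi\chi_{\mathcal A}$. The relation $p^{2-k}\lambda_\sigma(p)[x]=[px]+\sum_{s\bmod p}[(x+s)/p]$ gives
$$\sum_{\mathcal B\subset\mathcal A}\mathcal L(\psi\chi_{\mathcal B})\prod_{p\in\mathcal A\setminus\mathcal B}\big(p^{2-k}\lambda_\sigma(p)-2\psi\chi_{\mathcal B}(p)\big)=\sum_{a\in(\Z/c_{\mathcal A})^\times}\psi(a)\prod_{p\in\mathcal A}\Big(1+\Big(\frac ap\Big)\Big)\Big[\frac a{c_{\mathcal A}}\Big].$$
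The right side has valuation at least $|\mathcal A|-3k$. By induction on $|\mathcal A|$ we get $v(\mathcal L(\psi\chi_{\mathcal A}))\ge\eta|\mathcal A|-3k$. Take $\mathcal A=\mathcal S$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{Lvalues}}

Choose forms $F_1,\dots,F_w$ with coefficients in $\Z$ that are a basis of a complement $W$ of $\mathcal M_k$. Since elements of $\mathcal M_k$ are constant on $\Cl_D$, it is enough to consider $F\in W$.

Fix a large integer $J$. For $\alpha\le J$ and $i\le w$ choose primes $\ell_{\alpha i}$, $q_{\alpha i}$ and a set $\mathcal P_{\alpha i}$ as in Proposition \ref{large}. We arrange that all these primes are distinct and that their reciprocals sum to at most $1/J$. Let $S_0$ consist of these primes and $2$. Let $X$ be large, $Y=\log\log X$, and let $j_{\alpha i}$ be least with $q_{\alpha i}^{j_{\alpha i}}\ge(\log Y)^4$.

Fix $\alpha$. For $i=1,\dots,w$ in turn, we choose an index $m_{\alpha i}=p_0\ell_{\alpha i}^3q_{\alpha i}^{j_{\alpha i}}$, a character $\chi_i$ and a large newform $\sigma_i$. Put $f^\alpha_i=f_{m_{\alpha i},\chi_i}$. By \eqref{part}, the $\sigma_i$-part of $f^\alpha_i(F)$ is a fixed form times a linear functional $\gamma_i(F)$. To make the choice at step $i$, we apply Proposition \ref{large} to a non-zero $F\in W$ killed by $\gamma_1,\dots,\gamma_{i-1}$, and take $\chi_i$ as at the end of \S\ref{jac}. Because of its level, $\sigma_i$ occurs only in the term $P_0h_{\chi_i}(\phi_{m_{\alpha i}}(F))$, so $\gamma_i(F)\ne0$. Thus $\gamma_1,\dots,\gamma_w$ are linearly independent on $W$.

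Let $g^\alpha_{il}$ be the sum of the $\sigma$-parts of $f^\alpha_i(F_l)$ over all large $\sigma$. It is regular, and $m_{\alpha i}\asymp(\log Y)^4$. The set of large $\sigma$ is stable under $\mathrm{Gal}(\overline\Q_2/\Q_2)$. So the coefficients of $g_{il}^\alpha$ lie in a fixed field $E$, generated over $\Q_2$ by a root of unity of $2$-power order. Condition (2) of Theorem \ref{half} follows from Lemma \ref{new}. For suitable $n_i\le(\log Y)^{O(1)}$, the determinant $\det(a(\mathcal E_{\sigma_i}g^\alpha_{il},n_i))$ is non-zero, and it is small by \eqref{small}. It is a $2$-integral combination of determinants $\det(a(g^\alpha_{il},n_i'))$, so condition (3) holds.

Let $\xi_0$ be a square class at $S_0$ that agrees with $n_0$ at $2$. Call $\alpha$ \emph{active} if $-\kappa\xi_0$ is a square at the $3w$ primes dividing $\prod_im_{\alpha i}$. Condition (1) holds for the active $\alpha$, so Theorem \ref{half} applies to them. As $\xi_0$ varies, the $\alpha$ are active independently, each with probability $8^{-w}$. Hence, apart from a proportion
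$$(1-16^{-w})^J+O(1/J)+o(1),$$
every squarefree $n\le X$ with $n\equiv n_0\pmod8$ satisfies $v(\det(a(g^\alpha_{il},n)))\le Y^{1/4}$ for some $\alpha$.

By the Siegel--Walfisz theorem and the Tur\'an--Kubilius inequality, all but $o(X)$ integers $n\le X$ have at least $\sqrt Y$ prime factors in each reduced class modulo each $8m_{\alpha i}$. For these $n$, Lemmas \ref{new} and \ref{val} give
$$v\big(a(f_i^\alpha(F_l),n)-a(g^\alpha_{il},n)\big)\ge Y^{1/3},$$
while $v(g^\alpha_{il})\ge-(\log Y)^{O(1)}$ by \eqref{small}. It follows that $\det(a(f^\alpha_i(F_l),n))\ne0$. By \eqref{kill}, no non-zero $F\in W$ is then invariant under $\Cl_{-\kappa n}^R$. Letting $X\to\infty$ and then $J\to\infty$ proves Theorem \ref{main}. \qed

\medskip
For Theorem \ref{Lvalues}, scale $F$ so that its coefficients lie in a number field $K$. Let $R$ be divisible by every $s$ with $\varphi(s)<H[K:\Q]$. By Theorem \ref{main}, for almost all $D$ there is a character $\Lambda$ with $\Lambda^R\ne1$ and $\sum_c\Lambda(c)a(F,c)\ne0$. This character has at least $H$ conjugates over $K$, and the sum is non-zero for each of them. These sums are Bessel periods of the tempered representation $\pi_F$. By \cite{FM}, a non-zero Bessel period forces $L(\frac12,\pi_F\times\theta(\Lambda))\ne0$. \qed

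\begin{remark}
The proof shows that, for $F\notin\mathcal M_k$ and almost all $D$, one has $a(F,T)\ne0$ for some $T$ of discriminant $D$ that represents an integer less than $(\log\log\log|D|)^5$.
\end{remark}

\section{Modular forms of half-integral weight}

It remains to establish Theorem \ref{half}.

\subsection{Notations and preliminaries}\label{prelim}

Let $U_p$ and $V_p$ be the usual operators on Fourier series. For a finite set of primes $S$, let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$. Let $\OO$ be the ring of integers of a finite extension of $\Q_2$, with uniformizer $\varpi$. Let $f\in S_{k-1/2}(N,\chi)$ have coefficients and character values in $\OO$, and let $\bar f$ be its reduction modulo $2$ or modulo $\varpi$.

Since $\theta\equiv1\pmod2$, the series $\bar f$ is also the reduction of the weight $k$ form $f\theta$. So the operators $T_p=U_p+\chi(p)V_p$, $p\nmid N$, acting on the module they generate from $\bar f$, generate a finite $\OO$-algebra $\TT(\bar f)$. It is a quotient of a Hecke algebra of weight $k$ and level $N$. Shimura's formula \cite{Sh}
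\begin{equation}\label{shim}
a(f|T(p^2),n)=a(f,p^2n)+\chi(p)\Big(\frac{(-1)^{k-1}n}p\Big)p^{k-2}a(f,n)+\chi(p)^2p^{2k-3}a(f,n/p^2)
\end{equation}
shows that
\begin{equation}\label{square}
T_p^2f\equiv f|T(p^2)\pmod 2.
\end{equation}
Hence, on squaring matrix entries, the residual representations of $\TT(\bar f)$ become those of Shimura lifts occurring in $f$.

Now let $f$ be regular, with $v(f)=0$. The residual representations are then absolutely irreducible. By Carayol \cite{Ca} there is a representation $\rho$ of $\mathrm{Gal}(\overline\Q/\Q)$ in $\GL_2(\TT(\bar f))$, unramified outside $N$, with $\tr\rho(\Frob_p)=T_p$ and $\det\rho=\chi$. Modulo $\varpi$ the determinant is trivial. We have $a(\bar f,p)=a(T_p\bar f,1)$. The $\OO$-span of the traces is an ideal, because $\tr g\tr h=\tr gh+\det h\tr gh^{-1}$. It lies in no maximal ideal, so it is all of $\TT(\bar f)$. As $f$ is supported on integers prime to $N$, we obtain:
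\begin{equation}\label{frob}
\parbox{0.82\textwidth}{$p\mapsto a(\bar f,p)$ is a non-zero function of the Frobenius of $p$ in a finite Galois extension unramified outside $N$.}
\end{equation}

We use Chebotarev's theorem in the form of \cite[Thm.~1.1]{TZ}. Let $K/\Q$ be Galois of degree $n_K$ and absolute discriminant $D_K$, and put $M=D_Kn_K^{n_K}$. For $x\ge M^{c_1}$, the number of primes up to $x$ with Frobenius in a class $\mathcal C$ is
\begin{equation}\label{cheb}
\frac{|\mathcal C|}{n_K}\big(\Li(x)-\vartheta(\mathcal C)\Li(x^{\beta})\big)\Big(1+O\big(e^{-c_2\log x/\log M}+e^{-\sqrt{c_2\log x/n_K}}\big)\Big).
\end{equation}
Here $c_1,c_2>0$ are absolute constants and $\beta$ is a possible exceptional zero. The function $\vartheta$ is zero or, by Stark \cite{St}, a quadratic character. Also $\log D_K\le n_K(\log n_K+\sum_{p\mid D_K}\log p)$.

\subsection{Restriction to square classes}

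\begin{lemma}\label{restrict}
Let $f\ne0$ be regular of level $N$, let $p\nmid N$ and $\epsilon=\pm1$. The forms
$$f'=\sum_{(\frac np)=\epsilon}a(f,n)e(n\tau),\qquad f''=\sum_{(\frac np)=\epsilon}a(f,pn)e(n\tau)$$
are regular of level $Np^2$. They satisfy $v(f')=v(f)$ and $v(f'')\le v(f)+2v(p^2-1)$.
\end{lemma}

\begin{proof}
Both operations commute with the Hecke operators away from $Np$ and change the character at most by a quadratic one. This gives regularity. Assume that $v(f)=0$. The Legendre symbol at $p$ is independent of Frobenius in any field unramified at $p$. So $v(f')=0$ by \eqref{frob}.

The group $\SL_2(\F_p)=\Gamma_1(N)/(\Gamma_1(N)\cap\Gamma(p))$ acts on forms of level $\Gamma_1(N)\cap\Gamma(p)$, and the action preserves $v$. After multiplication by $\theta$, this is the $q$-expansion principle on the curve classifying an embedding of $\mu_N$ and a full level $p$ structure. That curve is smooth over $\Z_2[\mu_p]$ with geometrically irreducible fibres; see \cite{KM} and \cite[\S12.3]{DI}.

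The form $y(\tau)=\sum a(f,pn)e(n\tau/p)$ is $p^{-1}$ times the trace of $f(\tau/p^2)$ from $\Gamma^0(p^2)$ to $\Gamma^0(p)$. So it is fixed by a Borel subgroup, and it defines an equivariant map $\iota$ from $\overline\Z_2[\mathbb P^1(\F_p)]$ to forms. The $p+1$ points go to the $y(\tau+s)$, $s\bmod p$, and to one more form $y_\infty$. By the definition of $T(p^2)$, the sum of these forms is $p\,f|T(p^2)$. By \eqref{shim}, $y_\infty$ is integral and $a(y_\infty,n)=c(\frac np)a(f,n)$ for $p\nmid n$, where $c$ is a unit.

Let $L$ be the lattice of elements of degree zero. It spans the Steinberg representation, which is irreducible of dimension $p$. By Schur orthogonality, the image of the integral group ring contains $(p^2-1)\mathrm{End}(L)$. If $(\frac ap)=\epsilon$, then $\sum_se(-as/p)y(\tau+s)$ is the image of a primitive vector of $L$, and its valuation is at least $v(f'')$. So every form in $\iota(L)$ has valuation at least $v(f'')-v(p^2-1)$. One such form is $(p+1)y_\infty-p\,f|T(p^2)$. If $v(f'')>2v(p^2-1)$, then $y_\infty$ is congruent modulo the maximal ideal to a regular form of level $N$. This contradicts \eqref{frob}, because of the factor $(\frac np)$.
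\end{proof}

\subsection{Two lemmas on matrix groups}

Let $\mathcal R=\prod\mathcal R_i$ be a finite commutative $\F_2$-algebra, with the $\mathcal R_i$ local, and let $\mathfrak r$ be its radical. We regard residue fields as subrings. Let $G\subset\GL_2(\mathcal R)$ be a subgroup whose image modulo $\mathfrak r$ is $\prod\SL_2(\F_i)$, for subfields $\F_i\subset\mathcal R_i$ with $|\F_i|\ge8$. Write $u(b)=\mat1b01$ and $u'(c)=\mat10c1$. By Schur--Zassenhaus we may conjugate $G$ so that it contains
$$\mathcal H=\{\diag(\zeta,\zeta^{-1}):\zeta\in\textstyle\prod\F_i^\times\}.$$

\begin{lemma}\label{roots}
The sets $I=\{b:u(b)\in G\}$ and $I'=\{c:u'(c)\in G\}$ are $\prod\F_i$-modules that map onto $\prod\F_i$. The group $G$ is generated by $u(I)$, $u'(I')$ and its diagonal elements.
\end{lemma}

\begin{proof}
Conjugation by $\mathcal H$ gives the module structure. Let $B\subset\GL_2(\mathcal R)$ be an $\mathcal H$-stable group that is upper unipotent modulo $\mathfrak r$. Its composition factors as an $\mathcal H$-group are of three kinds: trivial, \emph{positive} (an $\F_i$ with action $\zeta^2$), or \emph{negative} (an $\F_i$ with action $\zeta^{-2}$). No positive factor is isomorphic to a negative one, since $2^s\not\equiv-1\pmod{2^a-1}$ for $a\ge3$. Let $|B|_+$ be the product of the orders of the positive factors.

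We claim that $|B\cap u(\mathcal R)|=|B|_+$. This is clear if $\mathfrak r=0$. Otherwise take a non-zero ideal $\mathfrak a\subset\mathfrak r$ with $\mathfrak{ra}=0$. Let $B'$ consist of the elements of $B$ that are upper unipotent modulo $\mathfrak a$. By induction on $|\mathcal R|$, we have $|B'|_+=|B|_+$. The lower left entry is a homomorphism on $B'$, and the diagonal part is a homomorphism on its kernel. Neither image has a positive factor, and the final kernel is $B\cap u(\mathcal R)$. This proves the claim.

Apply the claim to the kernel $G_1$ of reduction modulo $\mathfrak r$, and to the preimage in $G$ of the upper unipotent group. Comparing the two shows that $I$ maps onto $\prod\F_i$. The same argument works for $I'$. By coprime action, the diagonal subgroup of $G_1$ accounts for all its trivial factors. Counting, we find that $G_1$ is the product of its lower unipotent, diagonal and upper unipotent subgroups. The lemma follows.
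\end{proof}

Let $G^2$ be the subgroup generated by the squares in $G$.

\begin{lemma}\label{bias}
Assume that $G\subset\SL_2(\mathcal R)$ and that $x^\nu=0$ for all $x\in\mathfrak r$. Let $\lambda:\mathcal R\to\F_2$ be additive, and let $\mathcal C$ be a coset of $G^2$ on which $\lambda\circ\tr$ is not identically zero. Then
$$\frac1{|\mathcal C|}\sum_{\gamma\in\mathcal C}(-1)^{\lambda(\tr\gamma)}\ll\frac{\nu(\log|G|)^2}{\min|\F_i|}.$$
\end{lemma}

\begin{proof}
After a diagonal conjugation, $1\in I$. Let $\mathcal B=\prod\mathcal B_i$ be the ring generated by $I=\prod I_i$ and $I'=\prod I_i'$. If $\diag(x,x^{-1})\in G$, then $x^2\in I$. So by Lemma \ref{roots} each element of $G$ is a scalar $z$ times an element of $\GL_2(\mathcal B)$. Taking determinants gives $z^2\in\mathcal B$, whence $G^2\subset M_2(\mathcal B)$. It follows that there is an $i$ such that $x\mapsto\lambda(\tr\gamma x)$ is non-zero on $M_2(\mathcal B_i)$ for every $\gamma\in\mathcal C$.

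Since $I_i'$ contains a unit, $\mathcal B_i$ is generated as an $\F_i$-algebra by $O((\log|G|)^2)$ products $bc$ with $b\in I_i$, $c\in I_i'$. Each of these satisfies a monic equation of degree $\nu$ over $\F_i$. So for some $n\ll\nu(\log|G|)^2$, the ring $M_2(\mathcal B_i)$ is spanned by the non-empty alternating products of at most $n$ matrices $u(b)-1$ and $u'(c)-1$. Put
$$g=u(b_1)u'(c_1)\cdots u(b_n)u'(c_n),\qquad b_s\in I_i,\ c_s\in I_i'.$$
Each factor is a commutator with an element of $\mathcal H$, so $g\in G^2$. Write $\lambda|_{\mathcal R_i}=\mathrm{Tr}_{\F_i/\F_2}\circ\lambda_i$ with $\lambda_i$ linear over $\F_i$. Then $\lambda_i(\tr\gamma(g-1))$ is a non-constant polynomial over $\F_i$ that is affine in each of the $2n$ vector variables.

Average $(-1)^{\lambda(\tr\gamma g)}$ over a variable that occurs in this polynomial. The result is zero unless a certain non-zero polynomial of degree less than $2n$ in the other variables vanishes. By the Schwartz--Zippel lemma, that happens with probability at most $2n/|\F_i|$. Now average over $\gamma\in\mathcal C$.
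\end{proof}

\subsection{The size of the Galois image}

We shall need to bound the image of $\rho$ for forms of very large level. This is possible because \eqref{square} confines most of the image to the kernel of Frobenius. For a finite commutative $\F_2$-algebra $\mathcal R$, let $g^{(2)}$ be the matrix obtained by squaring the entries of $g$. Put
$$\mathcal N=\{g\in\SL_2(\mathcal R):g^{(2)}=1\},\qquad\mathfrak n=\{x\in\mathcal R:x^2=0\}.$$
A direct calculation shows that
\begin{equation}\label{heis}
\partial:\mathcal N\to\mathfrak n\oplus\mathfrak n,\qquad\mat abcd\mapsto{}^t(ab,cd)
\end{equation}
is a homomorphism whose kernel consists of the scalars in $\mathcal N$. Checking on elementary matrices, one also finds $\partial(ghg^{-1})=g^{(2)}\partial(h)$ for $g\in\SL_2(\mathcal R)$.

In the rest of this subsection, $f$ is a regular form of level $N$ with coefficients and character values in $E$. The set $S$ is a finite set of primes containing those that divide $N$. Implied constants depend on $k$ and $E$.

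\begin{proposition}\label{selmer}
Let $\sigma$ be a Shimura lift occurring in $f$, and let $V=\F_\sigma^2$ be the space of $\bar\rho_\sigma$. Then $\log|H^1(G_S,V)|\le|S|N^{O(1)}$.
\end{proposition}

\begin{proof}
Let $g$ be the $\sigma$-part of $f$, scaled so that $v(g)=0$. Its coefficients lie in a ring $\OO$ of rank $N^{O(1)}$ over $\Z_2$. Let $\rho$ be the representation over $\TT(g\bmod2)$, and let $K$ be the field it cuts out. Then $\log[K:\Q]\le N^{O(1)}$. So $H^1(\mathrm{Gal}(K/\Q),V)$ has order at most $\exp(N^{O(1)})$, as does each local group $H^1(\Q_p,V)$. It therefore suffices to show that a class $c\in H^1(G_S,V)$ which is locally trivial at $S\cup\{\infty\}$ vanishes on $\mathrm{Gal}(\overline\Q/K)$.

Suppose that it does not. As $V$ is irreducible over $\F_2$, the class $c$ maps $\mathrm{Gal}(\overline\Q/K)$ onto $V$. By Lemma \ref{roots}, the image of $\rho$ contains a conjugate of $u(b)$ with $b$ a unit. By Chebotarev's theorem there is a prime $p\notin S$, with a Frobenius element $\varphi$, such that $\rho(\varphi)$ is this element and $c(\varphi)\notin(\varphi-1)V$. We shall construct a class that is ramified at $p$.

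We have $T_pg\equiv0\pmod2$. So $g_1=\frac12(U_p+\chi(p)V_p)g$ is an integral form of level $Np$, with the same Hecke eigenvalues as $g$ away from $Np$. By \eqref{shim},
$$a(g_1,pn)=c_\pm\,a(g,n)\qquad\text{when }(\tfrac np)=\pm1,$$
where $c_+-c_-$ is a unit. The numbers $c_\pm$ are integral by Lemma \ref{restrict}. Hence $\bar g_1=g_1\bmod\varpi$ is non-zero. Let $\rho_1$ be the representation in $\SL_2(\TT(\bar g_1))$. For primes $p'\nmid Np$, the coefficient $a(\bar g_1,pp')$ is a function of $\rho_1(\Frob_{p'})$. So the last display and \eqref{frob} show that $\rho_1(\iota)\ne1$ for some $\iota$ in the inertia group at $p$.

We claim that $\rho_1(\iota)$ is not scalar. The series $\bar g_1$ is the reduction of $g_1(\tau)\theta(p\tau)$, which has weight $k$ and level $\Gamma_1(N)\cap\Gamma_0(p)$. Let $t(\cdot)$ be the trace of Galois, with values in the Hecke algebra of that level. For all $\gamma$,
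$$t(\gamma\iota\varphi)-t(\gamma\varphi)=U_p\big(t(\gamma\iota)-t(\gamma)\big).$$
Indeed $\iota$ acts trivially for $p$-old eigenforms, and $(\iota-1)(\varphi-U_p)=0$ for $p$-new ones by local-global compatibility. If $\rho_1(\iota)=z$ were scalar, we would get $(t(\gamma\varphi)-U_pt(\gamma))(z-1)\bar g_1=0$. Choose $\gamma$ to be residually a non-trivial unipotent element opposite to $\varphi$. Then $t(\gamma)$ is nilpotent and $t(\gamma\varphi)$ is a unit in $\TT(\bar g_1)$. So $z=1$, a contradiction.

By \eqref{square}, the ring $\TT(\bar g_1)$ is local with maximal ideal $\mathfrak n$. Write $\rho_1(\gamma)=h(\gamma)\bar\rho_1(\gamma)$, where $\bar\rho_1$ is the residual representation and $h(\gamma)\in\mathcal N$. By \eqref{heis}, $\partial\circ h$ is a cocycle with values in $\bar\rho_1^{(2)}\otimes\mathfrak n$, which is a direct sum of copies of $V$. It is non-zero at $\iota$. Projecting to one copy gives a class $c'\in H^1(G_{S\cup\{p\}},V)$ that is ramified at $p$.

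The module $V$ is self-dual. The unramified subspace $V/(\varphi-1)V$ of $H^1(\Q_p,V)$ is an $\F_\sigma$-line, it is its own annihilator, and $c$ spans it. So the local pairing of $c$ and $c'$ is non-zero at $p$. It vanishes at all other places, contradicting global reciprocity.
\end{proof}

\begin{proposition}\label{size}
Let $f_1$ be obtained from $f$ by the operations of Lemma \ref{restrict} at primes of $S$, and scaled by an element of $E$ so that $v(f_1)=0$. Put $\mathcal R=\TT(f_1\bmod\varpi)$ and let $G\subset\SL_2(\mathcal R)$ be the image of Galois. Then $\log|G|\le|S|^2N^{O(1)}$, and there is $\nu\le N^{O(1)}$ such that $x^\nu=0$ for all nilpotent $x\in\mathcal R$.
\end{proposition}

\begin{proof}
The operators $T(p^2)$ act on the eigenforms in $f$ through an $\OO$-algebra of rank $\nu_0\le N^{O(1)}$. By \eqref{square}, the ring of squares in $\mathcal R$ has dimension at most $\nu_0$ over $\F_2$. So we may take $\nu=2\nu_0$. Also $G_0=G/(G\cap\mathcal N)$ has $\log_2|G_0|\le4\nu_0$.

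Let $Z$ be the group of scalars in $G$. By \eqref{heis}, $M=(G\cap\mathcal N)/Z$ is an $\F_2[G_0]$-module. Its composition factors are modules $V$ as in Proposition \ref{selmer}, and its cyclic submodules have dimension at most $4\nu_0$. Inflation-restriction gives
$$|\Hom_{G_0}(M,V)|\le|H^1(G_S,V)|\,|H^2(G_0,V)|,\qquad|Z|\le|H^1(G_S,\F_2)|\,|H^2(G/Z,\F_2)|.$$
For any finite group $B$ and $\F_2[B]$-module $V$, we have $\dim H^2(B,V)\le(\log_2|B|)^2\dim V$. To see this, restrict to a Sylow subgroup and recall that a group of order $2^n$ has a presentation with $n(n+1)/2$ relations.

The first inequality and Proposition \ref{selmer} now show that $M$ is generated by at most $|S|N^{O(1)}$ elements. Hence $\log|G/Z|\le|S|N^{O(1)}$. The second inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{half}}

Define $z$ by $\log\log z=\exp(\sqrt{\log Y})$. This quantity is $Y^{o(1)}$, but it exceeds every fixed power of $\log Y$. Write a squarefree $n\le X$ in $\xi_0$ as $n=dn'p'$, where $d$ is the product of its prime factors up to $z$ and $p'$ is its largest prime factor. All but $o(X)$ of these $n$ satisfy:
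\begin{enumerate}
\item[(a)] $\sum_{p\mid d}v(p^2-1)\le(\log\log z)^2$;
\item[(b)] $\tr\bar\rho_\sigma(\Frob_p)\ne0$ for all $p\mid n'$ and all $\sigma$ that occur;
\item[(c)] $p'>X^{1/Y}$.
\end{enumerate}
For (a), the mean of the sum is $O(\log\log z)$ by the Brun--Titchmarsh inequality. Statement (c) is standard. For (b), there are $(\log Y)^{O(1)}$ forms $\sigma$, and each cuts out a field of degree at most $\exp((\log Y)^{O(1)})$. So \eqref{cheb} applies for $x\ge z$. A proportion $O(1/|\F_\sigma|)$ of $\SL_2(\F_\sigma)$ has trace zero. Hence (b) fails for at most $X(\log Y)^{O(1)}Y^{-9}$ integers.

Fix $d$ and $n'$ satisfying (a) and (b). Put $S=S_0\cup\{p\mid d\}$, so that $|S|=Y^{o(1)}$. Fix also the square class $\xi$ of $p'$ at $S$, compatible with $\xi_0$. Put
$$\tilde g^\alpha_{il}=\sum_{s\in n'\xi}a(g^\alpha_{il},ds)e(s\tau).$$
By condition (1), these forms arise from the $g^\alpha_{il}$ by the operations of Lemma \ref{restrict}. As a function of any one $n_i$, the determinant in condition (3) is the sequence of coefficients of a regular form. Apply Lemma \ref{restrict} in each variable in turn. By (a), for each $\alpha$ there are $s_1,\dots,s_w$ with
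\begin{equation}\label{content}
v\big(\det(a(\tilde g^\alpha_{il},s_i))_{i,l}\big)\le(\log Y)^C+2w(\log\log z)^2\le Y^{1/4}.
\end{equation}

Let $\OO$ be the ring of integers of $E$; its residue field is $\F_2$. For each row $(\alpha,i)$, choose an $\OO$-basis of the integral forms in the $E$-span of $\tilde g^\alpha_{i1},\dots,\tilde g^\alpha_{iw}$. Let $x^\alpha_i(s)$ be the vector of $s$-th coefficients of this basis. The determinant in \eqref{content} equals $c_\alpha\Psi_\alpha(x_1^\alpha(s_1),\dots,x^\alpha_w(s_w))$, where $\Psi_\alpha$ is a multilinear form over $\OO$ that is non-zero modulo $\varpi$. By \eqref{content}, $v(c_\alpha)\le Y^{1/4}$. A non-zero $w$-linear form over $\F_2$ is non-zero at a proportion at least $2^{-w}$ of all points. So it suffices to show that the vectors $x^\alpha_i(n'p')\bmod\varpi$ are jointly equidistributed as $p'$ varies.

Take a non-trivial $\F_2$-linear combination $\bar g$ of the reductions of all the basis forms. By \eqref{square} and condition (2), the contributions of different rows are supported at different maximal ideals. So $\bar g\ne0$. Let $\mathcal R$ be the algebra generated by the $T_p$, $p\notin S$, on the Hecke module of $\bar g$. It is the product of the algebras of the contributing rows. Let $G\subset\SL_2(\mathcal R)$ be the image of the associated representation $\rho$ of $G_S$.

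At each maximal ideal, the image of $G$ is the simple group $\SL_2(\F)$ over the residue field $\F$. Every automorphism of this group is an inner automorphism times a field automorphism. Therefore different maximal ideals give different kernels, and $G$ maps onto the product of these groups. By Proposition \ref{size}, Lemma \ref{bias} applies with $\nu(\log|G|)^2=Y^{o(1)}$.

By (b), the element $T_{n'}=\prod_{p\mid n'}T_p$ is a unit in $\mathcal R$. So $\lambda(t)=a(tT_{n'}\bar g,1)$ is a non-zero functional on $\mathcal R$. As in \S\ref{prelim}, it follows that $\lambda\circ\tr\rho\ne0$. We have
$$a(\bar g,n'p')=\lambda(\tr\rho(\Frob_{p'})),$$
and this vanishes unless $p'\in\xi$. The class $\xi$ defines a coset of $G_S^2$, whose image in $G$ is a coset $\mathcal C$ of $G^2$. Thus $\lambda\circ\tr$ is not identically zero on $\mathcal C$. By Lemma \ref{bias}, the mean of $(-1)^{\lambda\circ\tr}$ over $\mathcal C$ is $O(Y^{-9})$.

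Let $K$ be the compositum of the field cut out by $\rho$ with all quadratic fields unramified outside $S$. Both $n_K$ and $\log D_K$ are at most $\exp(Y^{o(1)})=(\log X)^{o(1)}$. The function $\vartheta$ in \eqref{cheb} is constant on $\xi$. The prime $p'$ ranges over the primes of class $\xi$ in an interval $\mathcal I\subset(X^{1/Y},X/dn']$. So \eqref{cheb} gives
$$\sum_{p'\in\mathcal I\cap\xi}(-1)^{a(\bar g,n'p')}\ll Y^{-9}\,\#\{p'\in\mathcal I\cap\xi\}+\frac X{dn'}\exp\big(-(\log X)^{1/3}\big).$$
Summed over $d$, $n'$ and $\xi$, the right side is $o(X)$. There are at most $2^{Aw^2}$ combinations $\bar g$, so the required equidistribution holds with total error $o(X)$. The proportion of $n$ at which all $A$ forms $\Psi_\alpha$ vanish modulo $\varpi$ is therefore at most $(1-2^{-w})^A+o(1)$. This proves Theorem \ref{half}. \qed

\begin{thebibliography}{99}\small
\bibitem{An} A. N. Andrianov, \emph{Euler products corresponding to Siegel modular forms of genus 2}, Russian Math. Surveys 29 (1974).
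\bibitem{Be} J. Bella\"iche, \emph{Image of pseudo-representations and coefficients of modular forms modulo $p$}, Adv. Math. 353 (2019).
\bibitem{BD} S. B\"ocherer and S. Das, \emph{On fundamental Fourier coefficients of Siegel modular forms}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{BT} A. Burungale and Y. Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.
\bibitem{BH} C. Bushnell and G. Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.
\bibitem{Ca} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem{CMS} F. Comtat, J. Marzec-Ballesteros and A. Saha, \emph{Bounds on Fourier coefficients and global sup-norms for Siegel cusp forms of degree 2}, arXiv:2307.07376.
\bibitem{DS} S. Das and A. Sarkar, \emph{Statistics of fundamental Fourier coefficients of cusp forms}, arXiv:2611.30687.
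\bibitem{DI} F. Diamond and J. Im, \emph{Modular forms and modular curves}, CMS Conf. Proc. 17 (1995).
\bibitem{EZ} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.
\bibitem{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).
\bibitem{FM} M. Furusawa and K. Morimoto, \emph{On the Gross--Prasad conjecture with its refinement for $(\mathrm{SO}(5),\mathrm{SO}(2))$ and the generalized B\"ocherer conjecture}, arXiv:2205.09503.
\bibitem{Gr} V. Gritsenko, \emph{The action of modular operators on the Fourier--Jacobi coefficients of modular forms}, Mat. Sb. 119 (1982).
\bibitem{GKZ} B. Gross, W. Kohnen and D. Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).
\bibitem{JLS} J. J\"a\"asaari, S. Lester and A. Saha, \emph{On fundamental Fourier coefficients of Siegel cusp forms of degree 2}, J. Inst. Math. Jussieu 22 (2023).
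\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton, 1985.
\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. 178 (2009).
\bibitem{KS} W. Kohnen and N.-P. Skoruppa, \emph{A certain Dirichlet series attached to Siegel modular forms of degree two}, Invent. Math. 95 (1989).
\bibitem{KN} D. Kriz and A. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.
\bibitem{Me} L. Merel, \emph{Universal Fourier expansions of modular forms}, Lecture Notes in Math. 1585 (1994).
\bibitem{OS} K. Ono and C. Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. 134 (1998).
\bibitem{OA} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026.
\bibitem{Sa} A. Saha, \emph{Siegel cusp forms of degree 2 are determined by their fundamental Fourier coefficients}, Math. Ann. 355 (2013).
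\bibitem{SS} A. Saha and R. Schmidt, \emph{Yoshida lifts and simultaneous non-vanishing of dihedral twists of modular $L$-functions}, J. London Math. Soc. 88 (2013).
\bibitem{Sh} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. 97 (1973).
\bibitem{SZ} N.-P. Skoruppa and D. Zagier, \emph{Jacobi forms and a certain space of modular forms}, Invent. Math. 94 (1988).
\bibitem{Sm} A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, preprint, 2025.
\bibitem{St} H. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974).
\bibitem{TZ} J. Thorner and A. Zaman, \emph{A unified and improved Chebotarev density theorem}, Algebra Number Theory 13 (2019).
\bibitem{We} R. Weissauer, \emph{Endoscopy for $\GSp(4)$ and the cohomology of Siegel modular threefolds}, Lecture Notes in Math. 1968, Springer, 2009.
\bibitem{Za} D. Zagier, \emph{Sur la conjecture de Saito--Kurokawa}, Progr. Math. 12 (1981).
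\bibitem{Zh} C. Zhao, \emph{A criterion for elliptic curves with lowest $2$-power in $L(1)$}, Math. Proc. Cambridge Philos. Soc. 121 (1997).
\end{thebibliography}

\end{document}
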